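\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{An elementary proof of the vanishing of negative $K$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that $K_q(X) = 0$ for every noetherian scheme $X$
of finite dimension $d$ and every $q < -d$, using no resolution of
singularities, flattening, trace maps, pro-descent, or derived schemes.
\end{abstract}

\maketitle

\section*{Introduction}

Weibel asked in~\cite[Question~2.9]{weibel} whether, in the noetherian
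setting, the $K$-groups are zero in degrees below minus the dimension.
For schemes essentially of finite type over a field $k$, the answer was
shown to be yes by Corti\~{n}as, Haesemeyer, Schlichting, and
Weibel~\cite{chsw} when $k$ has characteristic zero, and by Geisser and
Hesselholt~\cite[Theorem~A]{gh} when $k$ is an infinite perfect field of
positive characteristic that admits strong resolution of singularities;
see also Krishna~\cite{krishna}. The general case was settled by Kerz,
Strunk, and Tamme~\cite[Theorem~B]{kst}. The purpose of this paper is to
give a simpler proof of the theorem of Geisser and Hesselholt. The
argument has no use for their hypotheses on $k$, or for $k$ itself, so
it proves the general statement.

\begin{bigthm}\label{vanishing}
If $X$ is a noetherian scheme of finite dimension $d$, then $K_q(X) = 0$
for all $q < -d$.
\end{bigthm}

A scheme essentially of finite type over a field is noetherian, so
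Theorem~\ref{vanishing} contains~\cite[Theorem~A]{gh}. Examples of
Kelly~\cite{kellyexamples} show that the noetherian hypothesis cannot be
omitted.

The proof is by induction on $d$, and its new step is the following.

\begin{bigthm}\label{adjoin}
Let $d \geqslant 0$, and suppose that Theorem~\ref{vanishing} holds in
dimensions less than $d$. Let $A$ be a noetherian domain of dimension at
most $d$, and let $x$ be a non-zero element of its field of fractions.
Then the map
$$K_q(A) \to K_q(A[x]) \oplus K_q(A[x^{-1}])$$
is injective for all $q < -d$.
\end{bigthm}

To see why, write $x = a/b$ and consider the hypersurface
$H \subset \mathbb{P}_A^1$ with equation $bT_1 = aT_0$. The group
$K_q(A)$ injects into $K_q(H)$, because $\sO(-1)$ has no cohomology on
$\mathbb{P}_A^1$. The scheme $H$ may be reducible, but its dimension is
still at most $d$. Hence, by the inductive hypothesis, the vanishing of
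a class in $K_q(H)$ can be tested on the irreducible components of the
two standard affine charts. These are $\Spec A[x]$, $\Spec A[x^{-1}]$,
and components that map to subschemes of $\Spec A$ of smaller dimension.

By Theorem~\ref{adjoin}, a non-zero class remains non-zero after we
adjoin a suitable one of $x$ and $x^{-1}$. Zorn's lemma then produces a
valuation ring over which the class is non-zero. This contradicts the
following result of Kelly and Morrow~\cite[Theorem~1.3]{kellymorrow},
which we prove directly from Hilbert's syzygy theorem.

\begin{bigthm}\label{valuation}
If $V$ is a valuation ring, then $K_q(V) = 0$ for all $q < 0$.
\end{bigthm}

We compare this with the earlier proofs. Those in~\cite{chsw}
and~\cite{gh} rest on resolution of singularities, cdh-descent, and a
comparison with cyclic or topological cyclic homology. The proof
in~\cite{kst} annihilates a given class by a blow-up, which Kerz and
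Strunk~\cite[Proposition~5]{kerzstrunk} obtain from the flattening
theorem of Raynaud and Gruson~\cite{raynaudgruson}. It concludes by
pro-descent for abstract blow-ups, whose proof requires derived schemes
and pro-excision for simplicial rings; see
also~\cite[Section~8]{elmantomorrow}. Closest to the present argument is
the variant sketched by Kerz~\cite{kerz} and developed by Kelly, Saito,
and Tamme~\cite[Section~6]{kellysaitotamme}, which combines flattening
and derived blow-ups with reductions of ideals. Our scheme $H$ is in fact
the derived blow-up of $(a,b)$ in the sense of~\cite{kst}, and
Lemma~\ref{injective} is the easiest case of the injectivity in the
blow-up formulas of Thomason~\cite{thomason} and of~\cite{kst}. The
simplification comes from using only two generators at a time. The
derived blow-up of a noetherian domain is then an ordinary scheme, and
its dimension does not go up.

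Several other ideas are borrowed. Bhatt and
Scholze~\cite[Section~2]{bhattscholze} reduce a descent statement to
blow-ups of ideals with two generators, and
Kelly~\cite[Section~2]{kellychain} observes that the rh-topology on
affine schemes is generated by one closed covering together with the two
charts of the blown-up plane. Enlarging a scheme to a local complete
intersection and discarding the extra components by induction is a device
of Haesemeyer~\cite[Theorem~6.4]{haesemeyer}. Lemma~\ref{open} replaces
the spectral sequence argument of~\cite[Proposition~3]{kerzstrunk}.

All rings are commutative, and the empty scheme has dimension $-1$. We
write $K_q(X)$ for the non-connective $K$-groups of Thomason and
Trobaugh~\cite{tt}. For $X = \Spec R$ and $q \leqslant 1$, they are the
groups $K_q(R)$ of Bass~\cite{bass}. If $\alpha \in K_q(X)$ and $Y$ is an
$X$-scheme, then $\alpha_Y \in K_q(Y)$ denotes the pull-back of $\alpha$,
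and similarly for rings.

\section{Open and closed coverings}

The following five standard facts are all that we use about $K$-theory.

\begin{enumerate}
\item[(K1)] For open subsets $U$ and $W$ of a noetherian scheme, there is
a natural exact sequence~\cite[Theorem~8.1]{tt}
$$K_{q+1}(U \cap W) \xrightarrow{\partial} K_q(U \cup W) \to
K_q(U) \oplus K_q(W).$$

\item[(K2)] If $X$ is the limit of a cofiltered diagram of quasi-compact
and quasi-separated schemes $X_i$ with affine transition maps, then
$K_q(X) = \colim K_q(X_i)$~\cite[Theorem~7.2]{tt}. In particular, $K_q$
preserves filtered colimits of rings.

\item[(K3)] A proper morphism $f \colon Y \to X$ of finite Tor-dimension
between noetherian schemes induces maps $f_* \colon K_q(Y) \to K_q(X)$,
and $f_*f^*$ is multiplication by the class
$[Rf_*\sO_Y] \in K_0(X)$~\cite[3.16, 3.17, 6.5]{tt}.

\item[(K4)] Let $R$ be a ring and let $q \leqslant 0$. If $I$ is a
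nilpotent ideal, then $K_q(R) \to K_q(R/I)$ is an
isomorphism~\cite[II.2.2, III.4.1]{kbook}. If $I$ and $J$ are ideals with
$I \cap J = 0$, then there is a natural exact
sequence~\cite[Theorem~XII.8.3]{bass}
$$K_{q+1}(R/(I+J)) \to K_q(R) \to K_q(R/I) \oplus K_q(R/J).$$

\item[(K5)] For every ring $R$ and $q \leqslant 0$, the group
$K_{q-1}(R)$ is, by definition~\cite[III.4.1]{kbook}, the cokernel of
$$K_q(R[t]) \oplus K_q(R[t^{-1}]) \to K_q(R[t^{\pm 1}]).$$
\end{enumerate}

For the rest of this section, we fix $d \geqslant 0$ and $q < -d$, and we
suppose that Theorem~\ref{vanishing} holds in dimensions less than $d$.
Thus, for noetherian schemes $Z$,
\begin{equation}\label{hypothesis}
K_q(Z) = K_{q+1}(Z) = 0 \quad \text{if } \dim Z < d.
\end{equation}
For $d = 0$, this says only that the empty scheme has trivial $K$-groups.

\begin{lemma}\label{open}
Let $X$ be a noetherian scheme of dimension at most $d$. If
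$\alpha \in K_q(X)$ is zero on each member of an open covering of $X$,
then $\alpha = 0$.
\end{lemma}

\begin{proof}
Since $X$ is noetherian, there is an open subset $U$ that is maximal with
the property $\alpha_U = 0$. Suppose that some point $y \in X$ lies
outside $U$. Let $W$ range over the affine open neighborhoods of $y$ with
$\alpha_W = 0$; these form a neighborhood basis at $y$. The schemes
$U \cap W$ form a cofiltered diagram with affine transition maps and
with limit $Z = U \times_X \Spec \sO_{X,y}$. This is an open subscheme
of $\Spec \sO_{X,y}$ that misses the closed point, so $\dim Z < d$.
By~(K2) and~\eqref{hypothesis},
$$\colim_W K_{q+1}(U \cap W) = K_{q+1}(Z) = 0.$$
Choose one $W$. By~(K1), we have $\alpha_{U \cup W} = \partial \beta$ for
some $\beta \in K_{q+1}(U \cap W)$. After shrinking $W$, we have
$\beta = 0$, and hence $\alpha_{U \cup W} = 0$. This contradicts the
maximality of $U$.
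\end{proof}

\begin{lemma}\label{closed}
Let $B$ be a noetherian ring of dimension at most $d$. If
$\alpha \in K_q(B)$ satisfies $\alpha_{B/\p} = 0$ for every minimal prime
$\p$ of $B$, then $\alpha = 0$.
\end{lemma}

\begin{proof}
By~(K4), we may take $B$ to be reduced. Let $\p_1, \dots, \p_m$ be its
minimal primes. We use induction on $m$, the case $m \leqslant 1$ being
trivial. Put $I = \p_1$ and $J = \p_2 \cap \dots \cap \p_m$, so that
$I \cap J = 0$. We have $\alpha_{B/I} = 0$ by assumption and
$\alpha_{B/J} = 0$ by induction. No minimal prime contains $I + J$, so
$\dim B/(I+J) < d$, and $K_{q+1}(B/(I+J)) = 0$ by~\eqref{hypothesis}. The
exact sequence in~(K4) now gives $\alpha = 0$.
\end{proof}

\section{The hypersurface $bT_1 = aT_0$}

Let $A$ be a noetherian domain of finite dimension, let $a$ and $b$ be
non-zero elements of $A$, and put $x = a/b$. Let
$H \subset \mathbb{P}_A^1$ be the closed subscheme defined by
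$bT_1 - aT_0$. Its two standard affine charts are the spectra of
$$B = A[t]/(bt - a) \quad \text{and} \quad B' = A[s]/(as - b).$$

\begin{lemma}\label{injective}
The pull-back $K_q(A) \to K_q(H)$ is injective for every $q$.
\end{lemma}

\begin{proof}
Since $bT_1 - aT_0$ is a non-zero section of $\sO(1)$ on the integral
scheme $\mathbb{P}_A^1$, we have an exact sequence
$$0 \to \sO(-1) \to \sO \to \sO_H \to 0.$$
The sheaves $\sO(-1)$ and $\sO$ are flat over $A$, so the proper morphism
$f \colon H \to \Spec A$ has finite Tor-dimension. Moreover,
$R\Gamma(\mathbb{P}_A^1, \sO(-1)) = 0$ and
$R\Gamma(\mathbb{P}_A^1, \sO) = A$, so $[Rf_*\sO_H] = 1$. By~(K3),
$f_*f^*$ is the identity.
\end{proof}

\begin{lemma}\label{chart}
{\rm (i)} We have $\dim A[x] \leqslant \dim B \leqslant \dim A$.

{\rm (ii)} For every prime $\p$ of $B$, the map $A \to B/\p$ factors
through $A/bA$ or through $A[x]$.
\end{lemma}

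\begin{proof}
The domain $A[t]$ has dimension
$\dim A + 1$~\cite[Theorem~15.4]{matsumura}, the ring $B$ is its quotient
by a non-zero ideal, and $A[x]$ is a quotient of $B$. This proves~(i).
If $b \in \p$, then $A \to B/\p$ factors through $A/bA$. Otherwise, it
extends to a map from $A[b^{-1}]$ to the field of fractions of $B/\p$.
This map takes $x$ to the class of $t$, and hence takes $A[x]$ into
$B/\p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{adjoin}]
Write $x = a/b$, and let $\alpha \in K_q(A)$ be zero over $A[x]$ and over
$A[x^{-1}]$. Since $\dim A/bA < d$, it is also zero over $A/bA$
by~\eqref{hypothesis}. Lemma~\ref{chart} shows that $\dim B \leqslant d$
and that $\alpha_{B/\p} = 0$ for every prime $\p$ of $B$. Therefore,
$\alpha_B = 0$ by Lemma~\ref{closed}. Interchanging $a$ and $b$, we find
that $\dim B' \leqslant d$ and $\alpha_{B'} = 0$. Now Lemma~\ref{open}
gives $\alpha_H = 0$, and Lemma~\ref{injective} gives $\alpha = 0$.
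\end{proof}

\section{Valuation rings}

The proof of Theorem~\ref{valuation} follows the idea
of~\cite[Proposition~5]{kerzstrunk}, which is to extend a vector bundle
on a torus to a perfect complex. Over a valuation ring this needs no
flattening. The finiteness that it does need comes from a standard use of
Nakayama's lemma; compare~\cite{nagata}.

Let $V$ be a valuation ring with maximal ideal $\m$, and give
$S = V[T_0, \dots, T_n]$ its usual grading. For a graded $S$-module $M$,
we put $\overline{M} = M/\m M$. Thus $\overline{S}$ is a polynomial ring
over a field.

\begin{lemma}\label{syzygy}
Every finitely generated graded $S$-module $M$ that is torsion-free over
$V$ has a finite resolution by finitely generated graded free
$S$-modules.
\end{lemma}

\begin{proof}
Choose an exact sequence of graded modules
$$0 \to N \to F \to M \to 0$$
with $F$ finitely generated and graded free. Each homogeneous component
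$M_j$ is a finitely generated torsion-free $V$-module, and hence is free.
So the sequence splits over $V$ in each degree. It follows that each
$N_j$ is finitely generated over $V$ and that
$$0 \to \overline{N} \to \overline{F} \to \overline{M} \to 0$$
is exact. Since $\overline{S}$ is noetherian, $\overline{N}$ has a finite
set of homogeneous generators. By Nakayama's lemma, applied to each
$N_j$, homogeneous lifts of these generate $N$. Hence $N$ satisfies the
same hypotheses as $M$, and it suffices to prove the lemma for $N$.

By Hilbert's syzygy theorem over $\overline{S}$, finitely many
repetitions of this step reduce us to the case where $\overline{M}$ is
graded free. In this case, we define $F \to M$ by lifting a homogeneous
basis of $\overline{M}$. This map is surjective by Nakayama's lemma in
each degree. The second exact sequence then shows that
$\overline{N} = 0$, so $N = 0$, again by Nakayama's lemma.
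\end{proof}

\begin{proof}[Proof of Theorem~\ref{valuation}]
Let $n = -q \geqslant 1$, and put $T = T_0 \cdots T_n$ and
$t_i = T_i/T_0$. The degree zero part of $S[T^{-1}]$ is
$L = V[t_1^{\pm 1}, \dots, t_n^{\pm 1}]$. The functor
$M \mapsto M[T^{-1}]_0$ from graded $S$-modules to $L$-modules is exact,
and it takes $S(j)$ to the free module $T_0^j L$.

Let $P \subset L^m$ be a finitely generated projective $L$-module.
Multiplying a finite set of generators of $P$ by a large power of $T$, we
obtain homogeneous elements of $S^m$. They generate a graded submodule
$M \subset S^m$ with $M[T^{-1}]_0 = P$. By Lemma~\ref{syzygy}, it follows
that $P$ has a finite resolution by finitely generated free $L$-modules.
Therefore, $K_0(L)$ is generated by $[L]$. By~(K5), there are surjections
$$K_0(L) \to K_{-1}(V[t_1^{\pm 1}, \dots, t_{n-1}^{\pm 1}]) \to \dots
\to K_{-n}(V).$$
The first of them annihilates $[L]$, since this class comes from
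$V[t_1^{\pm 1}, \dots, t_{n-1}^{\pm 1}][t_n]$. Hence $K_{-n}(V) = 0$.
\end{proof}

\section{Proof of Theorem~\ref{vanishing}}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
Let $d \geqslant 0$ and $q < -d$, and suppose by induction that the
theorem holds in dimensions less than $d$. By Lemmas~\ref{open}
and~\ref{closed}, it is enough to show that $K_q(A) = 0$ for every
noetherian domain $A$ of dimension at most $d$.

Suppose that $\alpha \in K_q(A)$ is non-zero. Let $Q$ be the field of
fractions of $A$, and consider the set of rings $R$ with
$A \subset R \subset Q$ and $\alpha_R \neq 0$. It contains $A$, and
by~(K2), it is closed under unions of non-empty chains. By Zorn's lemma,
it has a maximal element $V$.

Since $K_q(V) \neq 0$, Theorem~\ref{valuation} shows that $V$ is not a
valuation ring. So there is a non-zero $x \in Q$ such that neither $x$
nor $x^{-1}$ lies in $V$. By maximality, $\alpha$ is zero over $V[x]$ and
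over $V[x^{-1}]$. By~(K2), there is a finitely generated $A$-subalgebra
$A' \subset V$ such that $\alpha$ is already zero over $A'[x]$ and over
$A'[x^{-1}]$. The ring $A'$ is a noetherian domain with field of
fractions $Q$, and $\dim A' \leqslant d$ by repeated use of
Lemma~\ref{chart}~(i). Theorem~\ref{adjoin} now gives $\alpha_{A'} = 0$.
Hence $\alpha_V = 0$, which is a contradiction.
\end{proof}

The same argument proves the other half of Weibel's conjecture, which is
also due to Kerz, Strunk, and Tamme~\cite[Theorem~B]{kst}.

\begin{theorem}
If $X$ is a noetherian scheme of finite dimension $d$, then the pull-back
$K_q(X) \to K_q(\mathbb{A}_X^r)$ is an isomorphism for all
$q \leqslant -d$ and $r \geqslant 0$.
\end{theorem}

\begin{proof}
Fix $r$. The zero section gives a natural decomposition
$$K_{q+1}(\mathbb{A}_X^r) = K_{q+1}(X) \oplus E_q(X),$$
and we must show that $E_q(X) = 0$ for $q < -d$. Besides their vanishing
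on the empty scheme, the proof of Theorem~\ref{vanishing} used only the
following properties of the functors $K_q$: (K1), (K2), (K4) for $q < 0$,
Lemma~\ref{injective}, and Theorem~\ref{valuation}. We verify these for
the functors $E_q$.

The first three pass to natural direct summands; here we use that~(K4)
holds for $K$-theory also in degree $0$. Lemma~\ref{injective} for $E_q$
follows from the same lemma for $K_{q+1}$ and the domain
$A[y_1, \dots, y_r]$. Finally, in the proof of Theorem~\ref{valuation},
take $S = V[T_0, \dots, T_{n+r}]$ while keeping $T = T_0 \cdots T_n$. We
find that, for all $n \geqslant 0$, the group
$K_0(V[y_1, \dots, y_r][t_1^{\pm 1}, \dots, t_n^{\pm 1}])$ is generated
by the free module of rank one. For $n = 0$, this gives $E_{-1}(V) = 0$.
For $n \geqslant 1$, it gives $K_{-n}(V[y_1, \dots, y_r]) = 0$ by~(K5),
and hence $E_{-n-1}(V) = 0$.
\end{proof}

\end{document}
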